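\documentclass[11pt]{amsart}
\usepackage{geometry,amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Zl}{\mathbb Z_{(p)}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{hom}}
\newcommand{\holim}{\operatorname*{holim}}
\newcommand{\hocolim}{\operatorname*{hocolim}}
\newcommand{\hRmod}{\operatorname*{hRmod}}
\newcommand{\Ebarmn}{\overline{\mathrm{Emb}}_c(\R^m,\R^n)}
\newcommand{\Embmn}{\mathrm{Emb}_c(\R^m,\R^n)}
\newcommand{\Imn}{\mathrm{Imm}_c(\R^m,\R^n)}
\newcommand{\calE}{\mathcal E^{m,n}_\pi}
\newcommand{\calO}{\mathcal O}
\newcommand{\calU}{\mathcal U}
\newcommand{\calG}{\mathcal G}
\newcommand{\calM}{\mathcal M}
\newcommand{\frg}{\mathfrak g}
\newcommand{\frf}{\mathfrak f}
\newcommand{\fra}{\mathfrak a}
\newcommand{\balls}{\mathtt B}
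\newcommand{\chains}{\mathtt C_*}
\newcommand{\Conf}{\mathrm C}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Odd-primary homotopy of spaces of long embeddings]{Graph-complexes and stable stems computing the odd-primary homotopy of spaces of long embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Arone and Turchin expressed the rational homotopy groups of the space of long embeddings $\R^m\hookrightarrow\R^n$ modulo immersions as the homology of a graph-complex. We show that the same complex, with coefficients in the stable homotopy groups of spheres, computes the homotopy groups localized at an odd prime $p$, torsion included. The result holds for all $n\geq m+3$, in positive degrees up to $(p-1)(n-m-2)-m$. We also show that this bound cannot be raised by $2p-4$.
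\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{s:intro}

\subsection{Overview}
This paper is concerned with torsion in the homotopy groups of spaces of long embeddings. Fix a linear inclusion $\R^m\subset\R^n$, $m\geq1$. Write $\Embmn$ and $\Imn$ for the spaces of smooth embeddings and immersions that differ from it only on a compact set, and $\Ebarmn$ for the homotopy fiber of $\Embmn\to\Imn$ over the inclusion. Arone and Turchin \cite[Theorem~2.1]{AT2} found a complex $\calE$ of connected uni-$\geq3$-valent graphs, now usually called the hairy graph-complex, such that
\begin{equation}\label{eq:rational}
\pi_i\Ebarmn\otimes\Q\cong\HH_i(\calE\otimes\Q)
\end{equation}
for $n\geq2m+2$. Fresse, Turchin and Willwacher \cite{FTW} extended this to $n\geq m+3$. Both proofs go through models of the little discs operads in characteristic zero, so they give no information on torsion. Our aim is to lift \eqref{eq:rational} from $\Q$ to $\Zl$.

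Two earlier results come closest. For $m=1$, Boavida de Brito and Horel \cite[Corollary~C]{BH2} identify $\pi_i\mathrm{Emb}_c(\R,\R^n)\otimes\Zl$ with the second page of the Goodwillie--Weiss spectral sequence when $i<2p+2n-4$ (when $i<2p$ if $n=4$). For all $n\geq m+3$, $n\geq5$, Mu\~noz-Ech\'aniz \cite[Theorem~B]{ME} describes $\Embmn$ away from $2$ in the concordance stable range, roughly $i<2n-m-5$. That range does not grow with $p$, and the description corresponds to graphs with at most one cycle. The theorem below treats all $m$ and graphs with any number of cycles, in a range that grows like the product of the prime and the codimension.

\subsection{Homotopy of $\Ebarmn$ in terms of graphs and stable stems}
We take $\calE$ over $\Z[\frac12]$, see Subsection~\ref{ss:hairy}, and denote by $\pi_b^S$ the $b$-th stable homotopy group of spheres.

\begin{theorem}\label{t:main}
Let $n\geq m+3$, let $p$ be an odd prime, and put
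$$
N=(p-1)(n-m-2)-m.
$$
For $1\leq i\leq N$ there is an isomorphism
\begin{equation}\label{eq:main}
\pi_i\Ebarmn\otimes\Zl\;\cong\bigoplus_{a+b=i}\HH_a\bigl(\calE\otimes\pi_b^S\otimes\Zl\bigr).
\end{equation}
The sum is over $a\in\Z$ and $b\geq0$.
\end{theorem}

Since $N$ tends to infinity with $p$, the theorem contains \eqref{eq:rational} for all $n\geq m+3$ and $i\geq1$. It determines each of these homotopy groups, in terms of a finite complex and the stable stems, away from an explicit finite set of primes. For instance, it gives $\pi_i\Ebarmn\otimes\Z[\frac16]$ for $1\le i\leq4n-5m-8$. The isomorphism depends on choices. We leave out $\pi_0$, which is described integrally in \cite{Hae,Gau}, and we make no claim at the prime $2$.

The range is optimal up to a constant that depends only on $p$.

\begin{theorem}\label{t:sharp}
Let $p$ be an odd prime and let $q\geq2p$ be even. For $m=(p-1)(q-2)-1$ and $n=m+q$, the two sides of \eqref{eq:main} are not isomorphic for some $i$ with $N<i\leq N+2p-4$.
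\end{theorem}

In particular the coefficient $p-1$ in $N$ cannot be replaced by any larger number.

For $m=1$, Theorem~\ref{t:main} also determines the homotopy of the space of long knots itself in degrees $i<(p-1)(n-3)$, see Corollary~\ref{c:knots}. This range is longer than that of \cite{BH2} exactly when $(p-3)(n-5)>8$. For small $p$ or small codimension, the results of \cite{BH2,ME} cover some degrees that ours does not.

\subsection{Ideas behind Theorem~\ref{t:main}}
In degrees $\leq N$, manifold calculus presents $\Ebarmn$ as a homotopy limit of configuration spaces of at most $p-1$ points. We replace each configuration space by a spectrum, which is cut out of the suspension spectrum of its loop space by the power map. The homotopy limit becomes a spectrum $\calG$. We then split $\calG$ by two operators. The first comes from the Grothendieck--Teichm\"uller group and separates complexities. The second is a cabling operation and separates Hodge degrees. In the relevant range each summand has the homology of one summand of $\calE$. This homology is spread over so few degrees that the summand must be a wedge of Moore spectra there, and this accounts for the stable stems in \eqref{eq:main}.

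Several ingredients are borrowed. The Grothendieck--Teichm\"uller action, and the idea of using its weights modulo $p-1$ in embedding calculus, are due to Boavida de Brito and Horel \cite{BH1,BH2}. The reduction to $\Gamma$- and $\Omega$-modules follows \cite{AT1,AT2,Pir}. Splitting suspensions by the eigenvalues of a self-map is classical, see \cite{CS}. The principle that $p$-local homotopy theory is Lie-algebraic below $p$ times the connectivity appears in \cite{Anick,Heuts}. Turchin \cite{Turchin} suggested that cabling should produce the Hodge splitting for long knots. Proposition~\ref{p:P} adapts to characteristic $p$ an argument from \cite{LV,SW}.

\subsection{A section by section outline}
Section~\ref{s:graphs} is algebraic. It describes the graph-complex over the $p$-adic integers as a complex of derived maps of $\Gamma$-modules. Section~\ref{s:limits} contains what we need from manifold calculus. In Section~\ref{s:spectra} we construct $\calG$ and compare it with $\Ebarmn$. In Section~\ref{s:splitting} we split $\calG$ and prove Theorem~\ref{t:main}. Section~\ref{s:range} gives two corollaries and the proof of Theorem~\ref{t:sharp}.

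Throughout, $\Z_p$ denotes the $p$-adic integers, and
$$
q=n-m\geq3,\qquad d=n-2\geq2,\qquad K=p-1,\qquad\text{so that}\quad N=K(d-m)-m.
$$
We fix a positive integer $\lambda$ that generates $\Fp^\times$, and for $1\le r\le K$ we put
$$
f_r(x)=\prod_{1\leq r'\leq K,\ r'\neq r}(x-\lambda^{r'}).
$$
Thus $f_r(\lambda^r)$ is a $p$-adic unit. Diagrams of spaces and spectra are understood in the $\infty$-categorical sense.

\section{Graph-complexes}\label{s:graphs}

\subsection{The complex $\calE$}\label{ss:hairy}
We recall the definition from \cite[Section~2.1]{AT2}. The generators are connected graphs with $s\geq1$ univalent \emph{external} vertices, $I\geq0$ \emph{internal} vertices of valence at least three, and $E$ edges. Loops and multiple edges may occur, and nothing is labeled. External vertices, internal vertices and edges have degrees $-m$, $-n$ and $n-1$. A graph is oriented by ordering the set of all its vertices and edges and by directing each edge. A change of order introduces the Koszul sign, and reversal of an edge introduces the sign $(-1)^n$. Over $\Z[\frac12]$ the resulting module $\calE$ is free on the graphs that have no orientation-reversing automorphism. The differential is the sum of all ways to split an internal vertex into two internal vertices joined by a new edge. The new vertex and the new edge are placed first in the order, and the new edge points to the new vertex.

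The differential preserves the \emph{Hodge degree} $s$ and the \emph{complexity} $t=E-I$, so $\calE=\bigoplus\calE(s,t)$. Connectedness gives $s\leq t+1$, with equality exactly for trees. The inequality $3I+s\leq2E$ gives $I\leq2t-s$. A graph has degree $(n-1)t-ms-I$. Hence $\calE(s,t)$ has finite rank and lies in the degrees $a$ with
\begin{equation}\label{eq:degrees}
\delta\leq a\leq\delta+2t-s,\qquad\text{where}\quad\delta=(n-3)t-(m-1)s\geq t(q-2)-m+1.
\end{equation}
In particular, the graphs of complexity $t\geq p-1$ have degree greater than $N$.

\subsection{Right $\Gamma$-modules $P^\bullet$ and $\frg$}\label{ss:P}
Let $\Gamma$ be the category of finite pointed sets $k_+=\{0,1,\dots,k\}$. A right $\Gamma$-module is a contravariant functor on $\Gamma$. In this section all modules are over $\Z_p$.

Following \cite{AT2}, let $D^k$ be the complex of graphs with $k$ labeled external vertices, of degree zero and any valence, and with internal vertices and orientations as above. Each connected component must contain an external vertex. The differential splits internal vertices as before. It also expands external vertices: a set of at least two half-edges at an external vertex is moved to a new internal vertex, which is joined to the external one by a new edge. The \emph{pieces} of a graph are the components that remain after deleting the external vertices (but not the edges ending there). Let $P^k\subset D^k$ be the subcomplex of graphs with exactly one piece, and $P^k(t)$ its part of complexity $t=E-I$. Superposition identifies $D^k$, as a graded module, with the graded symmetric algebra $\Sym(P^k)$.

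A pointed map $\gamma\colon k_+\to l_+$ induces a multiplicative chain map $\gamma^*\colon D^l\to D^k$. It is the sum of all ways to reattach the half-edges at each external vertex $i$ to vertices in $\gamma^{-1}(i)$. Thus $P^\bullet(t)$ is a complex of right $\Gamma$-modules.

For $x_1,\dots,x_r\in P^k$ let $\ell_r(x_1,\dots,x_r)$ be the one-piece part of $\partial(x_1\cdots x_r)$. An expansion merges the pieces whose half-edges it moves and leaves the others alone. So $\partial$ is the coderivation of $\Sym(P^k)$ with components $\ell_r$. Consequently $\ell_2$ makes $\Sigma^{-1}\HH(P^k)$ a graded Lie algebra, on which $\Gamma$ acts by Lie algebra maps.

Let $\frg(k)$ be the graded Lie algebra generated by elements $B_{ij}$ of degree $d$, $1\leq i\neq j\leq k$, subject to
\begin{equation}\label{eq:braid}
B_{ji}=(-1)^nB_{ij},\qquad[B_{ij},B_{uv}]=0,\qquad[B_{ij},B_{iu}+B_{ju}]=0
\end{equation}
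for distinct $i,j,u,v$. Write $\frg_t(k)$ for its part of \emph{weight} $t$, spanned by brackets of length $t$ and regarded as an ungraded module. Only weights $t<p$ will be used, so conventions for graded Lie algebras at $p=3$ play no role. The rule $\gamma^*B_{ij}=\sum B_{ab}$, with the sum over $\gamma(a)=i$ and $\gamma(b)=j$, makes $\frg_t$ a right $\Gamma$-module.

We use the following facts, see \cite[Theorem~2.3]{CG}. As a module, $\frg(k)=\frg(k-1)\oplus\frf$, where $\frf$ is the free Lie algebra on $B_{1k},\dots,B_{k-1,k}$. If $\Conf(k,\R^n)$ is the configuration space of $k$ labeled points, then $\HH_*(\Omega\Conf(k,\R^n);\Z_p)$ is torsion-free and is the enveloping algebra of $\frg(k)$. The class $B_{ij}$ is spherical and comes from letting the point $i$ orbit the point $j$.

\begin{proposition}\label{p:P}
For $t<p$, the homology of $P^\bullet(t)$ is concentrated in degree $td+1$, where it is isomorphic to $\frg_t$ as a right $\Gamma$-module.
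\end{proposition}

\begin{proof}
Let $e_{ij}$ be the graph with a single edge, directed from $i$ to $j$. It is a cycle. The first two relations \eqref{eq:braid} are clear for the $e_{ij}$. Both $\ell_2(e_{ij},e_{iu})$ and $\ell_2(e_{ij},e_{ju})$ are the tripod on $i,j,u$. Their orientations differ by reversing one edge and transposing two edges, that is, by the sign $(-1)^n(-1)^{n-1}=-1$. This gives the third relation. We obtain maps $\frg_t(k)\to\HH_{td+1}(P^k(t))$, compatible with $\Gamma$.

Since $\frg_t(k)$ is free, each of these lifts to a chain map between finite complexes of free $\Z_p$-modules. It suffices to prove that this chain map is a quasi-isomorphism modulo $p$, so we now work over $\Fp$.

As complexes, $P^k=P^{k-1}\oplus J$, where $J$ is spanned by the graphs that meet the vertex $k$. By induction on $k$, we need only show that $\frf\to\Sigma^{-1}\HH(J)$ is bijective in weights $<p$.

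Let $\bar J=\Sym^{\geq1}(J)\subset D^k$. This is the subcomplex of non-empty graphs all of whose pieces meet $k$. The edges $e_{ik}$ span a subcomplex $V$. The quotient $\bar J/V$ has a subcomplex $J'$ of graphs in which $k$ is univalent. Such a graph has one piece, and the neighbor of $k$ is internal. The remaining quotient $J''$ consists of the graphs in which $k$ has valence at least two. The component $J''\to J'$ of the differential moves all half-edges at $k$ to a new vertex. It is a bijection on oriented graphs, whose inverse contracts the edge at $k$. Hence $\bar J/V$ is acyclic and $\HH(\bar J)=V$.

We now induct on $t$. In weight one $J=\bar J$, and the claim holds. Let $2\leq t<p$, and filter the acyclic complex $\bar J(t)$ by the number $r\leq t$ of pieces. Since $r!$ is invertible, the first page of the spectral sequence is the weight $t$ part of the Chevalley--Eilenberg complex of $\Sigma^{-1}\HH(J)$. By induction it agrees with that of $\frf$ in the columns $r\geq2$. The Chevalley--Eilenberg complex of a free Lie algebra is acyclic in weights $2\leq t<p$. So the second page has only two columns, $r=2$ and $r=1$, and these are the kernel and the cokernel of $\frf\to\Sigma^{-1}\HH(J)$ in weight $t$. No further differential joins adjacent columns. Both columns therefore vanish.
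\end{proof}

\subsection{The graph-complex as a complex of derived maps}
Let $\Gamma_K\subset\Gamma$ be the full subcategory of sets with at most $K$ non-base elements. Let $\Omega_K$ be the category of sets with at most $K$ elements and surjections. Pirashvili's cross-effect $M\mapsto\hat M$ is an equivalence from right $\Gamma$-modules to right modules over the category of surjections, over any ring \cite{Pir}. It satisfies $M(k_+)\cong\bigoplus_{A\subset\{1,\dots,k\}}\hat M(A)$, and it restricts to an equivalence between right $\Gamma_K$-modules and right $\Omega_K$-modules. We write $\hRmod$ for the complex of derived maps.

Let $Q_s$ be the $\Gamma_K$-module $k_+\mapsto\HH_{ms}((S^m)^k;\Z_p)$, placed in degree $ms$. Its cross-effect is concentrated in arity $s$, where it is the $m$-th tensor power of the sign representation.

\begin{proposition}\label{p:Ext}
For $1\leq t\leq p-2$ and $1\leq s\leq K$,
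$$
\hRmod_{\Gamma_K}\bigl(Q_s,\Sigma^{td+1}\frg_t\bigr)\simeq\calE(s,t)\otimes\Z_p.
$$
\end{proposition}

\begin{proof}
By Proposition~\ref{p:P}, the left side is $\hRmod_{\Omega_K}(\hat Q_s,\hat P^\bullet(t))$. The bounded complex $\hat P^\bullet(t)$ is spanned by the graphs without isolated external vertices. Let $M^j\subset P^j(t)$ be spanned by the graphs whose external vertices are all univalent. It vanishes unless $j\leq t+1\leq K$.

A graph in $\hat P^l(t)$ is obtained from a graph in some $M^j$ by gluing its external vertices along a surjection $j\twoheadrightarrow l$, and these data are unique up to $\Sigma_j$. As $j!$ is invertible, we may identify coinvariants with invariants. This gives an isomorphism of graded $\Omega_K$-modules
$$
\hat P^\bullet(t)\cong\bigoplus_j\Hom_{\Sigma_j}\bigl(\Z_p[\Omega_K(j,\bullet)],M^j\bigr),
$$
as in the rational argument of \cite[Section~2.1]{AT2}. Maps from a module $X$ into the $j$-th summand are the same as $\Sigma_j$-maps $X(j)\to M^j$.

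Let $X_*\to\hat Q_s$ be a projective resolution. The modules $X_*(j)$ and $\hat Q_s(j)$ are projective over $\Z_p$, hence over $\Z_p[\Sigma_j]$. So $X_*(j)\to\hat Q_s(j)$ is an equivariant homotopy equivalence. It follows that derived maps from $\hat Q_s$ to $\hat P^\bullet(t)$ are computed by ordinary maps, which form $\Hom_{\Sigma_s}(\hat Q_s(s),M^s)$. The differential on $M^s$ splits internal vertices only. Identifying invariants with coinvariants once more, we get $\calE(s,t)\otimes\Z_p$.
\end{proof}

\section{Homotopy limits over discs}\label{s:limits}

\subsection{The Taylor approximation}
Let $j$ be $m$ or $n$, and let $W$ be an open subset of $S^j=\R^j\cup\infty$ containing $\infty$. Denote by $\calO(W)$ the poset of open sets $U$ with $\infty\in U\subset W$ that are diffeomorphic to a disjoint union of at most $K+1$ copies of $\R^j$. Taking components gives a functor $\pi_0\colon\calO(W)\to\Gamma_K$. Let $\calO^{st}\subset\calO(S^m)$ be the subposet of \emph{standard} sets. A standard set is the complement of a closed round ball $B_0\subset\R^m$ together with at most $K$ disjoint open round balls inside $B_0$.

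Consider the embeddings and the immersions $U\setminus\infty\to\R^n$ that agree with the inclusion near $\infty$. Let $F(U)$ be the homotopy fiber, over the inclusion, of the map from the embeddings to the immersions. This is a contravariant functor to pointed spaces. If $U$ has $k$ components not containing $\infty$, evaluation at one point in each gives an equivalence $F(U)\simeq\Conf(k,\R^n)$.

For $U\subset U'$, the resulting map of configuration spaces replaces each point by a small, possibly empty, cluster and adds some points far away. Its homotopy class depends only on $\pi_0U\to\pi_0U'$. So, as a functor to the homotopy category, $F$ factors through $\Gamma_K$; compare \cite[Section~1.2]{AT2}. The induced action on the classes $B_{ij}$ is the one in Subsection~\ref{ss:P}.

We call a diagram of spaces or spectra a \emph{$\Gamma$-diagram} if its homotopy groups factor through $\pi_0$, and thus form right $\Gamma_K$-modules. Applying any homotopy functor to $F$ gives a $\Gamma$-diagram.

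\begin{theorem}[\cite{GW,GK}]\label{t:GKW}
The map $\Ebarmn\to T:=\holim_{\calO(S^m)}F$ is $(N+1)$-connected.
\end{theorem}

This is the estimate that the $K$-th Taylor approximation of the embedding space is $(K(n-m-2)+1-m)$-connected, combined with the fact that the immersion space agrees with its Taylor approximations.

\subsection{Limits of $\Gamma$-diagrams}
In this subsection $\calU$ is either $\calO(W)$, or $\calO^{st}$ with $W=S^m$. Given a second such pair $(\calU',W')$, we say that a poset map $\phi\colon\calU\to\calU'$ \emph{covers} a pointed map $g\colon W\to W'$ if $g(U)\subset\phi(U)$ and $g\colon\pi_0U\to\pi_0\phi(U)$ is bijective for all $U$. The next lemma is a truncated, integral form of a formula from \cite{AT1}.

\begin{lemma}\label{l:Kan}
For a right $\Gamma_K$-module $M$ in abelian groups,
$$
\holim_{\calU}M\circ\pi_0\simeq\hRmod_{\Gamma_K}\bigl(\chains(W^\bullet),M\bigr).
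$$
If $\phi$ covers $g$, restriction along $\phi$ corresponds to the map induced by $g$. If $W\simeq S^m$, then $\chains(W^\bullet)$ is quasi-isomorphic to a complex of finitely generated projective $\Gamma_K$-modules in degrees $0,\dots,mK$. In particular ${\lim}^aM=0$ for $a>mK$ in that case.
\end{lemma}

\begin{proof}
By adjunction, the left side is the complex of derived maps to $M$ from the derived left Kan extension of the constant module $\Z$. The value of this extension at $k_+$ is the chain complex of
$$
\hocolim_{U\in\calU}\,(\pi_0U)^k\;\xleftarrow{\ \simeq\ }\;\hocolim_{U\in\calU}\,U^k\;\longrightarrow\;W^k.
$$
As $k\leq K$, the sets $U$ for which $U^k$ contains a given point of $W^k$ form a non-empty cofiltered poset. So the second map is an equivalence by \cite[Theorem~A.3.1]{Lurie}. This zigzag is natural in $(\phi,g)$.

For the last assertion, use the simplicial model $\Delta^m/\partial\Delta^m$ of $S^m$. In each simplicial degree we get the module $k_+\mapsto\Z[Z^k]$ for a finite pointed set $Z$. Its cross-effect is the sum of the modules $\Z[\Omega_K(\bullet,A)]$ over the subsets $A\subset Z\setminus *$ with $|A|\leq K$, so it is finitely generated projective. The normalized complex is degreewise a direct summand. It vanishes above degree $mK$, because $(S^m)^k$ has dimension $mk$.
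\end{proof}

\begin{lemma}\label{l:Postnikov}
Let $W\simeq S^m$, and let $X$ be a $\Gamma$-diagram on $\calU$.
\begin{enumerate}
\item[(i)] If $X$ consists of $c$-connected spectra, then $\holim X$ is $(c-mK)$-connected. Restriction along a map that covers a homotopy equivalence does not change $\holim X$.
\item[(ii)] If $X$ consists of pointed simply connected spaces, then $\pi_j\holim X\to\pi_j\holim\tau_{\leq b}X$ is bijective for $j\leq b-mK$, where $\tau_{\le b}$ is the Postnikov section.
\item[(iii)] If in \textup{(ii)} the homotopy groups are finitely generated, then the base component of $\holim X$ is nilpotent of finite type, and its $p$-completion is the base component of $\holim X^\wedge_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from Lemma~\ref{l:Kan} and the spectral sequence ${\lim}^a\pi_bX\Rightarrow\pi_{b-a}\holim X$, which has finitely many columns.

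For (ii), the Postnikov tower of $X$ is principal, so we have fibrations
$$
\holim\tau_{\leq b+1}X\to\holim\tau_{\leq b}X\to\holim\mathrm K(\pi_{b+1}X,b+2).
$$
The base has homotopy groups $\pi_j={\lim}^{b+2-j}\pi_{b+1}X$, so it is $(b+1-mK)$-connected. This gives (ii).

In (iii), Lemma~\ref{l:Kan} shows that these homotopy groups are finitely generated, and that completing $X$ tensors them with $\Z_p$. Now induct on $b$. Components of fibers of maps between connected nilpotent spaces of finite type are again nilpotent of finite type, and their formation commutes with $p$-completion \cite{MP}. By (ii) the tower stabilizes in each degree.
\end{proof}

\section{Passing to spectra}\label{s:spectra}

\subsection{Primitives of a loop space}
For a pointed space $Y$, let $\psi$ be the self-map of $\Omega Y$ given by precomposition with a degree $\lambda$ map of the circle. It is natural in $Y$, so $f_1(\psi)$ is an endomorphism of the spectrum-valued functor $Y\mapsto\Sigma^\infty\Omega Y$. Let $L(Y)$ be the $p$-completion of its telescope. We have a natural map and its adjoint,
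$$
\eta\colon\Sigma^\infty\Omega Y\to L(Y),\qquad\log\colon\Omega Y\to\Omega^\infty L(Y).
$$
By construction $\eta$ factors through $f_1(\psi)$. If $Y$ is simply connected of finite type, then $\Omega Y\to\Omega Y^\wedge_p$ is a mod $p$ homology equivalence, so $L(Y)\simeq L(Y^\wedge_p)$.

Recall that a bounded below $p$-complete spectrum with finite mod $p$ homology groups has homotopy and integral homology groups that are finitely generated over $\Z_p$.

\begin{proposition}\label{p:L}
Let $Y=\Conf(k,\R^n)$.
\begin{enumerate}
\item[(i)] The homology of $L(Y)$ is a quotient of $\widetilde\HH_*(\Omega Y;\Z_p)$ and is concentrated in the degrees $td$, $t\geq1$. For $t\leq K$, the map $\frg_t(k)\to\HH_{td}L(Y)$ is an isomorphism.
\item[(ii)] The map $\log\colon\Omega Y^\wedge_p\to\Omega^\infty L(Y)$ is bijective on $\pi_j$ for $j\leq pd-3$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $A=\HH_*(\Omega Y;\Fp)$. The mod $p$ homology of $L(Y)$ is the summand of the reduced part of $A$ on which $f_1(\psi)$ is invertible. It is concentrated in multiples of $d\geq2$. So $\HH_*L(Y)$ is free over $\Z_p$ and lies in the same degrees. By Nakayama's lemma it is a quotient of $\widetilde\HH_*(\Omega Y;\Z_p)$.

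On $A$, the map $\psi$ is the $\lambda$-fold coproduct followed by the product. It therefore acts by $\lambda^r$ on the quotient $\Sym^r(\frg(k)\otimes\Fp)$ of the Poincar\'e--Birkhoff--Witt filtration. In weight $t\leq K$ only $1\leq r\leq t$ occur, and among these $f_1(\lambda^r)\neq0$ only for $r=1$. This proves (i).

On the primitives of $A$, the operator $f_1(\psi)$ is multiplication by a unit. So $\eta_*$ is injective on primitives, and so is the coalgebra map $\log_*\colon A\to\HH_*(\Omega^\infty L(Y);\Fp)$, through which $\eta_*$ factors. A map of connected coalgebras that is injective on primitives is injective.

We now compare dimensions. Choose a basis of $\bigoplus_{t\leq K}\frg_t(k)$ consisting of iterated brackets. Samelson products realize it by a map $X\to\Omega Y$ from a wedge of spheres. By (i), the map $(\Sigma^\infty X)^\wedge_p\to L(Y)$ is $(pd-1)$-connected. Thus $\Omega^\infty L(Y)$ and $\Omega^\infty\Sigma^\infty X$ have the same mod $p$ homology in degrees $\leq pd-2$. The latter space splits stably into the extended powers $(X^{\wedge r})_{h\Sigma_r}$. These are $(pd-1)$-connected for $r\geq p$, and they have homology $\Sym^r\widetilde\HH_*(X;\Fp)$ for $r<p$. So in degrees $\leq pd-2$ the target of $\log_*$ has the same dimension as $A$, and $\log_*$ is bijective there.

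The two spaces in (ii) are simply connected, with homotopy groups finitely generated over $\Z_p$. The mod $p$ relative Hurewicz theorem now shows that $\log$ is $(pd-2)$-connected.
\end{proof}

\subsection{The spectrum $\calG$}
Define
$$
\calG=\Sigma\holim_{\calO(S^m)}LF.
$$
It is $p$-complete, and it is bounded below by Lemma~\ref{l:Postnikov}(i).

\begin{proposition}\label{p:G}
For $1\leq i\leq N$, one has $\pi_i\Ebarmn\otimes\Z_p\cong\pi_i\calG$.
\end{proposition}

\begin{proof}
The group $\pi_1\Ebarmn$ is abelian, since concatenation makes $\Ebarmn$ an $H$-space. By Theorem~\ref{t:GKW} and Lemma~\ref{l:Postnikov}(iii), the groups $\pi_i\Ebarmn$, $1\leq i\leq N$, are finitely generated, and
$$
\pi_i\Ebarmn\otimes\Z_p\cong\pi_i\holim F^\wedge_p=\pi_{i-1}\holim\Omega F^\wedge_p.
$$
We have $pd-3-mK=N+m+d-3\geq N$. So Proposition~\ref{p:L}(ii) and Lemma~\ref{l:Postnikov}(ii) show that
$$
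\log\colon\pi_{i-1}\holim\Omega F^\wedge_p\longrightarrow\pi_{i-1}\holim LF=\pi_i\calG
$$
is bijective. For $i\geq2$ it is a homomorphism.

For $i=1$ this needs an argument, because $\log$ is not an $H$-map. Let $G$ be the abelian group $\pi_0\holim\Omega F^\wedge_p$, written multiplicatively, and let $\fra\subset\Z[G]$ be the augmentation ideal. Stabilization gives a map of non-unital rings
$$
\iota\colon\fra\to\pi_0\holim\Sigma^\infty\Omega F^\wedge_p,
$$
and $\log x=\eta\iota(x-1)$ for $x\in G$. The $p$-fold product in the target of $\iota$ factors through $\pi_0\holim(\Sigma^\infty\Omega F^\wedge_p)^{\wedge p}$. This group vanishes by Lemma~\ref{l:Postnikov}(i), since $pd>mK$. Hence $\iota(\fra^p)=0$.

The map $\iota$ commutes with $\psi$, which acts on $G$ by $x\mapsto x^\lambda$ and hence on $\fra^r/\fra^{r+1}$ by $\lambda^r$. Therefore $f_1(\psi)\fra^2\subset\fra^p$. Since $\eta$ factors through $f_1(\psi)$, we get $\eta\iota(\fra^2)=0$. Finally,
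$$
\log(xy)-\log x-\log y=\eta\iota\bigl((x-1)(y-1)\bigr)=0.\qedhere
$$
\end{proof}

\subsection{Homology of $\calG$}
The natural map $\HH\Z\wedge\holim LF\to\holim(\HH\Z\wedge LF)$ is an equivalence. Indeed, this is true with a finite skeleton of $\HH\Z$ in place of $\HH\Z$. By Lemma~\ref{l:Postnikov}(i), the error made on either side becomes arbitrarily highly connected as the skeleton grows.

Write $H_t$ for the $\Gamma_K$-module $\HH_{td}LF$, so that $H_t=\frg_t$ for $t\leq K$. We obtain a spectral sequence of finitely generated $\Z_p$-modules
\begin{equation}\label{eq:ss}
E_2^{a,t}={\lim}^aH_t\ \Longrightarrow\ \HH_{td+1-a}\,\calG,\qquad t\geq1,\quad0\leq a\leq mK.
\end{equation}
Its differentials increase $t$. The $t$-th row lies in the total degrees $j$ with
\begin{equation}\label{eq:row}
td+1-mK\leq j\leq td+1.
\end{equation}

\section{Double splitting}\label{s:splitting}

\subsection{Complexity}
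Let $\balls_n$ be the little $n$-discs operad, with its operation of arity zero. Its aritywise $p$-completion is an $\infty$-operad.

\begin{theorem}[Boavida de Brito--Horel \cite{BH1,BH2}]\label{t:BH}
Let $1\leq m\leq n-2$ and $u\in\Z_p^\times$. The $\infty$-operad $(\balls_n)^\wedge_p$ has an automorphism under $\balls_m$ that acts by $u$ on $\HH_{n-1}(\balls_n(2);\Z_p)$.
\end{theorem}

This is stated for $m=1$ in \cite[Theorem~2.4]{BH2}. As recalled in the proof given there, \cite{BH1} writes the completion of $\balls_n$ as a tensor product of the completions of $\balls_{n-2}$ and $\balls_2$, and lets the Grothendieck--Teichm\"uller group act on the second factor only. The action therefore fixes the map from $\balls_{n-2}$. This is the form in which we use it, and it also underlies the relative formality theorem \cite[Theorem~B]{BH1}.

\begin{lemma}\label{l:sigma}
There is a self-map $\sigma$ of $\calG$ that acts on the spectral sequence \eqref{eq:ss} and multiplies the $t$-th row by $\lambda^t$.
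\end{lemma}

\begin{proof}
By Lemma~\ref{l:Postnikov}(i), we may compute $\calG$ and \eqref{eq:ss} over $\calO^{st}$. We use the description of $F$ on this poset from \cite{AT1}. Infinitesimal bimodules over an operad are presheaves on a topological category whose morphism spaces are disjoint unions of products of the spaces of the operad. For the operad $\balls_m$, the poset $\calO^{st}$ maps to this category. So an infinitesimal $\balls_m$-bimodule $X$ gives a diagram $U\mapsto X(k)$, where $k$ is the number of balls of $U$ inside $B_0$. A map $\balls_m\to X$ makes this diagram pointed, since $U$ itself defines a point of $\balls_m(k)$.

For $X=\balls_n$, the diagram is equivalent to $F$, as follows. Regard a point of $\balls_n(k)$ as $k$ discs in the $n$-ball with the same center and radius as $B_0$. Embed $U\setminus\infty$ by the inclusion outside $B_0$, and by translating and rescaling each ball of $U$ onto the equatorial $m$-disc of the corresponding $n$-disc. The straight-line homotopy to the inclusion consists of immersions. This defines a natural pointed equivalence $\balls_n(k)\to F(U)$.

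Take the automorphism of Theorem~\ref{t:BH} with $u=\lambda$. By the comparison between $\infty$-operads and operads in spaces \cite{CM}, the completion map and the automorphism can be represented by maps of operads under a cofibrant replacement of $\balls_m$. They are then maps of infinitesimal bimodules under this replacement. Weakly equivalent operads have equivalent indexing categories, and hence equivalent homotopy theories of infinitesimal bimodules. We thus get an automorphism of the pointed diagram $F^\wedge_p$ on $\calO^{st}$. It induces an automorphism of $LF\simeq LF^\wedge_p$, and so of $\calG$ and of \eqref{eq:ss}.

The maps that forget all but two points embed $\HH_{n-1}(\balls_n(k))$ in a sum of copies of $\HH_{n-1}(\balls_n(2))$. They commute with the automorphism, which therefore multiplies each $B_{ij}$ by $\lambda$. The $B_{ij}$ generate the loop space homology as an algebra. By Proposition~\ref{p:L}(i), the action on $H_t$ is multiplication by $\lambda^t$.
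\end{proof}

\subsection{Hodge degree}

\begin{lemma}\label{l:kappa}
The $t$-th row of \eqref{eq:ss}, graded by total degree, decomposes as
$$
\bigoplus_{s=1}^K\HH\Bigl(\hRmod_{\Gamma_K}\bigl(Q_s,\Sigma^{td+1}H_t\bigr)\Bigr).
$$
There is a self-map $\kappa$ of $\calG$ that acts on \eqref{eq:ss} and multiplies the $s$-th summand of each row by $\lambda^s$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:Kan}, the row is the homology of $\hRmod(C,\Sigma^{td+1}H_t)$, where $C=\chains((S^m)^\bullet;\Z_p)$. Let $\theta$ be the endomorphism of $C$ induced by a pointed self-map of $S^m$ of degree $\lambda$.

The base point splits $C$ as $\Z_p\oplus\widetilde C$. The constant module $\Z_p$ is represented by $0_+$, and $H_t(0_+)=0$, so it contributes nothing. The homology of $\widetilde C$ is $\bigoplus_{s=1}^KQ_s$, and $\theta$ acts on $Q_s$ by $\lambda^s$. Hence the localization $\widetilde C[f_s(\theta)^{-1}]$ has homology $Q_s$, and the map from $\widetilde C$ to the sum of these localizations is a quasi-isomorphism. This gives the decomposition, and $\theta$ acts on its $s$-th summand by $\lambda^s$. It remains to realize $\theta$ by a self-map of $\calG$.

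Let $S_\perp$ be the unit sphere in the orthogonal complement of $\R^m$ in $\R^n$, and let $W=S^n\setminus S_\perp$. The inclusion $S^m\subset W$ is a homotopy equivalence. Choose $\lambda-1$ small disjoint $(m+1)$-discs, disjoint from $\R^m$, each meeting $S_\perp$ transversely in its center. Join their boundaries to $\R^m$ by thin disjoint $(m+1)$-dimensional bands in $W$. Since $q\geq2$, each band can be twisted so as to induce either orientation on its disc. Push $\R^m$ across the bands and the discs, and extend to an ambient isotopy. With suitable orientations, we obtain a diffeomorphism $h$ of $\R^n$, compactly supported and isotopic to the identity, such that $h(S^m)\subset W$ and $h\colon S^m\to W\simeq S^m$ has degree $\lambda$.

Let $\rho\colon W_0\to S^m$ be an open tubular neighborhood in $S^n$, so thin that $W_0$ and $h(W_0)$ lie in $W$. Put $\nu(U)=\rho^{-1}(U)$. The poset maps $\nu,\,h\nu\colon\calO(S^m)\to\calO(W)$ cover the inclusion and $h$, respectively. There are natural pointed equivalences
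$$
F(h\nu U)\longrightarrow F(\nu U)\longrightarrow F(U).
$$
The first is the conjugation $e\mapsto h^{-1}eh$, and the second is restriction. Both are compatible, up to homotopy, with the identifications with configuration spaces. For the first, this holds because $h$ is isotopic to the identity.

Restricting along $\nu$ and $h\nu$ thus gives two maps
$$
\alpha,\beta\colon\Sigma\holim_{\calO(W)}LF\longrightarrow\calG,
$$
and corresponding maps of spectral sequences. By Lemmas~\ref{l:Kan} and~\ref{l:Postnikov}(i), $\alpha$ is an equivalence and an isomorphism on second pages. By Lemma~\ref{l:Kan}, the map $\kappa=\beta\alpha^{-1}$ acts on the second page through $\theta$.
\end{proof}

\subsection{Splitting the spectrum}
We need the following standard fact.

\begin{lemma}\label{l:Fitting}
Let $X$ be a bounded below $p$-complete spectrum with homology groups finitely generated over $\Z_p$. Let $\varphi$ be a self-map such that $\prod_{r=1}^K(\varphi-\lambda^r)$ is topologically nilpotent on each homology group. Then $X\simeq\bigvee_{r=1}^KX_r$, where $\HH_*X_r$ is the summand of $\HH_*X$ on which $\varphi-\lambda^r$ is topologically nilpotent.
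\end{lemma}

\begin{proof}
Let $X_r$ be the completed telescope of $f_r(\varphi)$. The mod $p$ homology of $X$ is the sum of the generalized eigenspaces for $\lambda,\dots,\lambda^K$, and $X\to X_r$ induces the projection onto the $r$-th one. So $X\to\bigvee X_r$ is an equivalence. The map $\HH_*X\to\HH_*X_r$ intertwines $f_r(\varphi)$ with an automorphism, so it kills all summands other than the $r$-th.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
\emph{Splitting by complexity.} Apply Lemma~\ref{l:Fitting} to $\sigma$. We get $\calG\simeq\bigvee_{t=1}^K\calG_t$. The differentials of \eqref{eq:ss} commute with $\sigma$, so they only join rows that are congruent modulo $K$. The rows congruent to $t$ form a spectral sequence converging to $\HH_*\calG_t$. By \eqref{eq:row}, the rows with index at least $K$ lie in degrees
\begin{equation}\label{eq:high}
j\geq Kd+1-mK=N+m+1\geq N+2.
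\end{equation}

Let $t\leq p-2$. The $t$-th row lies in degrees $\leq td+1$. The rows $t+K,\ t+2K,\dots$ lie in degrees $\geq td+1+K(q-2)\geq td+3$. So no differential enters or leaves the $t$-th row, and this row is all of $\HH_j\calG_t$ for $j\leq td+2$.

\emph{Splitting by Hodge degree.} We do not need $\kappa$ and $\sigma$ to commute. Let $\kappa_t$ be the composite $\calG_t\to\calG\xrightarrow{\kappa}\calG\to\calG_t$. On each $\HH_j\calG$, the projection onto $\HH_j\calG_t$ is a $p$-adic limit of polynomials in $\sigma$. It therefore preserves the filtration coming from \eqref{eq:ss}, and on the associated graded it is the projection onto the rows congruent to $t$. The map $\kappa$ also preserves this filtration. Hence $\kappa_t$ acts on the associated graded of $\HH_*\calG_t$ as $\kappa$ does.

By Lemmas~\ref{l:kappa} and~\ref{l:Fitting}, we get $\calG_t\simeq\bigvee_{s=1}^K\calG_{s,t}$. For $t\leq p-2$, Proposition~\ref{p:Ext} gives
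\begin{equation}\label{eq:Gst}
\HH_j\calG_{s,t}\cong\HH_j\bigl(\calE(s,t)\otimes\Z_p\bigr),\qquad j\leq td+2,
\end{equation}
and the right side vanishes for $j>td+1$. Since $s\leq t+1\leq K$ for every graph of complexity $t$, all Hodge degrees are accounted for. By \eqref{eq:high}, all homology of $\calG$ not listed in \eqref{eq:Gst} lies in degrees $\geq N+2$.

\emph{Moore spectra.} Fix $t\leq p-2$ and $1\le s\leq t+1$, and let $\delta$ be as in \eqref{eq:degrees}. By \eqref{eq:degrees} and \eqref{eq:Gst}, the spectrum $\calG_{s,t}$ is $(\delta-1)$-connected. As $\pi_b^S\otimes\Zl=0$ for $0<b<2p-3$, its Hurewicz map is bijective in degrees $\leq\delta+2p-4$. The complex $\calE(s,t)$ lies in degrees $\leq\delta+2t-s\leq\delta+2p-5$.

Write each nonzero group $\HH_a(\calE(s,t)\otimes\Z_p)$ as a sum of cyclic modules. By the previous paragraph, each generator is represented by an element of $\pi_a\calG_{s,t}$ of the same order. It thus defines a map to $\calG_{s,t}$ from $\Sigma^a\mathbb S^\wedge_p$, or from a Moore spectrum $\Sigma^a\mathbb S/p^r$. Let $\calM\to\calG$ be the wedge of all these maps, over all $a$, $s$ and $t\leq p-2$. It is injective on homology, and its cokernel lies in degrees $\geq N+2$. So its cofiber is $(N+1)$-connected. With Proposition~\ref{p:G}, this gives
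$$
\pi_i\Ebarmn\otimes\Z_p\cong\pi_i\calG\cong\pi_i\calM,\qquad1\leq i\leq N.
$$

Since $p$ is odd, the universal coefficient sequence for $\pi_*(\mathbb S/p^r)$ splits. Therefore
$$
\pi_i\calM\cong\bigoplus_{a+b=i}\ \bigoplus_{t\leq p-2}\ \bigoplus_s\HH_a\bigl(\calE(s,t)\otimes\pi_b^S\otimes\Z_p\bigr).
$$
The restriction on $t$ can be dropped, because $a\leq i\leq N$ and graphs of larger complexity have degree $>N$. So the two sides of \eqref{eq:main} become isomorphic after tensoring with $\Z_p$. Both are finitely generated $\Zl$-modules, so they are isomorphic.
\end{proof}

\begin{remark}
The isomorphisms in this proof are induced by maps of spaces. For $N\geq1$ they show that the $p$-completed base component of $\Omega\Ebarmn$ and the base component of $\Omega^{\infty+1}\calM$ have the same $(N-1)$-st Postnikov section.
\end{remark}

\section{Consequences and the range of validity}\label{s:range}

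\subsection{Torsion produced by rational classes}
The universal coefficient theorem turns Theorem~\ref{t:main} into the following statement.

\begin{corollary}
Let $r_a=\dim\HH_a(\calE\otimes\Q)$. For $1\leq i\leq N$, the group $\bigoplus_a(\pi^S_{i-a}\otimes\Zl)^{r_a}$ is a direct summand of $\pi_i\Ebarmn\otimes\Zl$. It is the whole group if $\HH_a(\calE)$ has no $p$-torsion for $a\leq i$.
\end{corollary}

For example, there is a rational class of complexity $3$ and degree $3n-m-7$ for all parities of $m$ and $n$ \cite[Section~3.4]{AT2}. So $\pi_b^S\otimes\Zl$ is a summand of $\pi_{3n-m-7+b}\Ebarmn\otimes\Zl$ whenever $3n-m-7+b\leq N$.

\subsection{Long knots}
We recall two classical facts, valid after localizing at $p$; see \cite[Chapter~XIII]{Toda}. For $q$ even,
\begin{equation}\label{eq:Serre}
\pi_j(\Omega^\infty\Sigma^\infty S^{q-1},S^{q-1})=
\begin{cases}0,&j<pq-2;\\ \Z/p,&j=pq-2.\end{cases}
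\end{equation}
Also, $\pi_jS^{2r}\cong\pi_{j-1}S^{2r-1}\oplus\pi_jS^{4r-1}$.

\begin{corollary}\label{c:knots}
Let $m=1$, $n\geq4$ and $1\leq i<(p-1)(n-3)$. The group $\pi_i\mathrm{Emb}_c(\R,\R^n)\otimes\Zl$ is obtained from the right side of \eqref{eq:main} by cancelling one summand $\pi^S_{i-n+3}\otimes\Zl$ and, if $n$ is odd, one summand $\pi^S_{i-2n+5}\otimes\Zl$.
\end{corollary}

\begin{proof}
One has $\overline{\mathrm{Emb}}_c(\R,\R^n)\simeq\mathrm{Emb}_c(\R,\R^n)\times\Omega^2S^{n-1}$ by \cite{Sinha}. By the facts just recalled, $\pi_{i+2}S^{n-1}\otimes\Zl$ is, in this range, the sum of the groups to be cancelled. Cancellation holds for finitely generated $\Zl$-modules.
\end{proof}

\subsection{Failure beyond the range}

\begin{proof}[Proof of Theorem~\ref{t:sharp}]
All groups below are localized at $p$. We have $N=1$. Put $i_0=N+2p-4=2p-3$, and note that $i_0\leq q-3$ and $m+i_0+q=pq-2$. We compute both sides of \eqref{eq:main} for $1\leq i\leq i_0$.

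Let $SG_q$ be the space of degree one self-maps of $S^{q-1}$, and let $SG$ be its stabilization. For $i\leq q-3$ one has
$$
\pi_i\Ebarmn\cong\pi_{m+i+1}(SG,SG_q).
$$
This follows from work of Lashof, Millett and Sakai; see \cite[Introduction and Lemma~5.3]{Gau}. Let $SF\subset SG_q$ be the subspace of pointed maps, so that $\pi_j(SG_q,SF)=\pi_jS^{q-1}$. The clutching map $S^{q-1}\to SO(q)\to SG_q$ of the tangent bundle of $S^q$ projects to $S^{q-1}$ with degree $\pm2$, and it is null in $SG$. Hence $\pi_j(SG_q,SF)\to\pi_j(SG,SF)$ is zero. The exact sequence of the triple becomes
$$
0\to\pi_{m+i+q}(\Omega^\infty\Sigma^\infty S^{q-1},S^{q-1})\to\pi_i\Ebarmn\to\pi_{m+i}S^{q-1}\to0.
$$
By \eqref{eq:Serre}, the last term is the finite group $A_i=\pi^S_{m+i-q+1}$. So the left side of \eqref{eq:main} is $A_i$ for $i<i_0$, and it has order $p\,|A_i|$ for $i=i_0$.

We turn to the right side. By \eqref{eq:degrees}, graphs with $s\leq t$ have degree at least $q-2>i_0$. So only trees contribute, and we sort them by complexity.

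For $t=1$ there is the single edge. It is nonzero because $q$ is even, it has degree $q-m-1$, and it contributes $A_i$.

For $2\leq t\leq p-2$ the complex of trees is acyclic. Indeed, by Proposition~\ref{p:Ext} its homology over $\Z_p$ consists of the groups $\operatorname{Ext}^*_{\Omega_K}(\hat Q_{t+1},\hat\frg_t)$. The module $\hat\frg_t$ vanishes in arities $>t+1$, as $\hat P^\bullet(t)$ does. Since $(t+1)!$ is invertible, $\hat Q_{t+1}$ has a projective resolution whose terms after the zeroth are generated in arities $>t+1$. So only $\operatorname{Ext}^0$ can be nonzero, and it is torsion-free. It vanishes rationally when $q$ is even, by \cite[Sections~3.2 and~3.5]{AT2}.

For $t\geq p$ the trees have degree at least $q>i_0$. For $t=p-1$ they have degree $p-I$ with $1\leq I\leq p-2$. So $\calE(p,p-1)$ lies in degrees $2,\dots,p-1$, all of which are less than $i_0$.

Suppose that $\calE(p,p-1)\otimes\Zl$ has nonzero homology in some degree $i$. Then the right side of \eqref{eq:main} in that degree is strictly larger than $A_i$, while the left side is $A_i$. If instead this complex is acyclic, then in degree $i_0$ the right side is $A_{i_0}$, while the left side is $p$ times larger. In both cases \eqref{eq:main} fails in a degree $N<i\leq i_0$.
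\end{proof}

\end{document}
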